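\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\np}{\nabla_{\parallel}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Absence of a roughening transition\\ for the uniaxial KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
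\maketitle

\begin{abstract}
We consider the KPZ equation whose nonlinearity involves only some of the coordinates, with a noise that is white in time and smooth in space. We show that if at least two coordinates are left out, then the height has bounded fluctuations and an Edwards--Wilkinson limit for every value of the coupling constant. This rules out a roughening transition in these dimensions, a question raised by T\"auber and Frey. It also gives the Gaussian limit, at any coupling, of a three-dimensional stochastic Burgers equation whose invariant measure is not explicit.
\end{abstract}

\section{Introduction}

\subsection{The main result}

Write the points of $\R^d$ as $x=(x^\parallel,x^\perp)\in\R^{d_\parallel}\times\R^{d_\perp}$, with $d_\parallel\ge1$, and let $\np$ be the gradient in $x^\parallel$, viewed as a vector in $\R^d$. The uniaxial KPZ equation is
\begin{equation}\label{e.main}
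\partial_t h=\frac12\Delta h+\frac12|\np h|^2+\beta V(t,x),\qquad h(0,x)\equiv0 .
\end{equation}
Here $\beta>0$ is the coupling constant, and
\[
V(t,x)=\int_{\R^d}\varphi(x-y)\dot W(t,y)dy ,
\]
where $\dot W$ is a space-time white noise on $\R\times\R^d$, and $\varphi$ is smooth, supported in the unit ball, and has integral one. The sign and size of the nonlinearity and the diffusivities in the two sectors have been normalized by rescaling, which only changes $\beta$ and $\varphi$. When $d_\perp\ge1$, the Cole--Hopf transform does not linearize \eqref{e.main}.

Our main result is that two linear directions are enough to keep the surface smooth, however strong the noise is.

\begin{theorem}\label{t.main}
Let $d_\perp\ge2$, and let $\beta>0$ be arbitrary. Then
\[
\sup_{t>0}\E\exp\big(\theta|h(t,0)-\E h(t,0)|\big)<\infty\qquad\text{for all }\theta>0 .
\]
Moreover, there are a positive definite matrix $a$ and a constant $\nu\ge\beta$ such that, as $\eps\to0$,
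\begin{equation}\label{e.limit}
\frac1{\eps^{(d-2)/2}}\int_{\R^d}\Big(h\big(\frac t{\eps^2},\frac x\eps\big)-\E h\big(\frac t{\eps^2},0\big)\Big)g(x)dx\Rightarrow\int_{\R^d}\U(t,x)g(x)dx ,
\end{equation}
jointly for any finite family of $t>0$ and $g\in C_c^\infty(\R^d)$. The limit solves the Edwards--Wilkinson equation
\begin{equation}\label{e.EW}
\partial_t\U=\frac12\nabla\cdot a\nabla\U+\nu\dot W,\qquad \U(0,x)\equiv0 .
\end{equation}
\end{theorem}

There is a corresponding statement for the steady state.

\begin{theorem}\label{t.stat}
Let $d_\perp\ge2$ and $\beta>0$. As $H\to\infty$, the solution started from zero at time $-H$, minus its mean, converges in every $L^p(\Pb)$, $p<\infty$, to a space-time stationary field $\Psi(t,x)$. For some constant $v$, the field $\Psi(t,x)+vt$ solves the equation in \eqref{e.main}. The convergence \eqref{e.limit} holds with $\Psi$ in place of $h$, and with $\U$ the stationary solution of the equation in \eqref{e.EW}, for the same $a$ and $\nu$.
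\end{theorem}

We assume $d_\perp\ge2$, and hence $d\ge3$, in all the proofs.

\subsection{The context}

The isotropic KPZ equation \cite{KPZ}, which is the case $d_\perp=0$, has a phase transition when $d\ge3$. For small $\beta$, its Edwards--Wilkinson limit was obtained by Magnen and Unterberger \cite{MU} and by Dunlap, Gu, Ryzhik and Zeitouni \cite{DGRZ}. The limit was extended to the whole $L^2$ region in \cite{CNN}, and in \cite{LZ} for lattice polymers. For large $\beta$ the associated polymer is in strong disorder \cite{MSZ}. These results go through the Cole--Hopf transform.

The anisotropic equation was studied by Wolf \cite{Wolf}, and the uniaxial case was introduced by Hwa \cite{Hwa} to describe driven line liquids. T\"auber and Frey \cite{TF} found, at one loop, that the presence of a roughening transition in \eqref{e.main} depends on the pair $(d_\parallel,d_\perp)$. They predicted that there is none when $d_\parallel\le d_\perp$. They also noted that an extrapolation of their expansion would give a transition in the physical case $(1,2)$, judged this to be most likely an artifact, and asked where the boundary between the two regimes lies. Kloss, Canet and Wschebor \cite{KCW}, using an approximate nonperturbative renormalization group, found a uniaxial transition above two dimensions when the sector dimensions differ enough.

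Theorem~\ref{t.main} confirms the prediction of \cite{TF} in $d\ge3$, including the case $(1,2)$. It also shows that there is no transition for $d_\perp\ge2$ no matter how large $d_\parallel$ is. The case $d_\perp=1$, $d_\parallel\ge2$ is not covered and remains open.

Several ingredients of the proof come from earlier work. We represent the solution by a controlled diffusion, as in the generalized polymers of Bakhtin and Khanin \cite{BK}, and we use shear invariance, as in \cite{BCK}. The first gain in the variance is obtained by the hypercontractive method of Talagrand \cite{Tal} and Benjamini, Kalai and Schramm \cite{BKS}; see \cite{Cha} for growth models. It is amplified by a BMO estimate of the kind found in \cite{Kaz}. The dyadic decomposition in Lemma~\ref{l.disp} is related to that of \cite{PU}. The iteration over scales is in the spirit of \cite{BrK,SZ}, and it leads to an analogue of Sinai's local limit theorem for polymers \cite{Sin}. The use of the Clark--Ocone formula to identify the effective noise follows \cite{DGRZ}.

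\subsection{Connection to the stochastic Burgers equation}

When $d_\parallel=1$, the slope $U=\partial_1h$ solves
\begin{equation}\label{e.SBE}
\partial_tU=\frac12\Delta U+\frac12\partial_1(U^2)+\beta\,\partial_1V .
\end{equation}
This is the driven diffusive equation of van Beijeren, Kutner and Spohn \cite{vBKS}, with a smooth random current along the drive. Cannizzaro, Gubinelli and Toninelli \cite{CGT} proved a Gaussian limit for the stochastic Burgers equation in $d\ge3$, with an isotropic noise and a regularization chosen so that white noise is invariant. They list models with a non-explicit invariant measure as a further challenge. The results for asymmetric exclusion \cite{CLO} and the recent two-dimensional results \cite{CMT,CKM} also rely on an explicit invariant measure. None is known for \eqref{e.SBE}.

Theorem~\ref{t.stat} gives, for every $d\ge3$ and $\beta>0$, a stationary solution $U=\partial_1\Psi$ of \eqref{e.SBE} such that $\eps^{-d/2}U(t/\eps^2,x/\eps)$ converges to $\partial_1\U$. At a fixed time, this limit is a Gaussian field with spectral density proportional to $\xi_1^2/(\xi\cdot a\xi)$. Thus it has long-range correlations and is not a white noise.

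\subsection{Notation}

(i) We write $X\les Y$ for $X\le CY$. Constants may depend on the dimensions, $\beta$, $\varphi$ and on parameters shown as subscripts, but not on times or positions.

(ii) We set $\la x\ra=1+|x|$, and $\mathsf v$ is the volume of the unit ball. A vector is \emph{parallel} if it lies in $\R^{d_\parallel}\times\{0\}$. The centered Gaussian density with covariance $ta$ is $G_t$, and the standard heat kernel on $\R^{d_\perp}$ is $G_t^\perp$.

(iii) For a time interval $I$, $\F_I$ is generated by the noise in $I\times\R^d$. The symbols $\E_I$ and $\Var_I$ refer to averaging over this noise, with the rest of the noise held fixed.

(iv) $\Ent(P|Q)$ is the relative entropy. We use Pinsker's inequality $d_{\rm TV}(P,Q)^2\le\frac12\Ent(P|Q)$.

(v) An event depending on a large parameter $T$ holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $\les_AT^{-A}$ for every $A$. A \emph{box} is a set $\{|x|\le T^A\}$, with $A$ arbitrary but fixed.

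(vi) $\delta=\delta(T)$ stands for $\exp(-(\log T)^c)$, where $c>0$ may decrease from line to line. For large $T$, this notation absorbs factors $\log^CT$, positive powers of $\delta$, the replacement of $T$ by a power of $T$, and sums of the form $\sum_{j\ge0}\delta(2^jT)$.

\section{Sketch of the proof}

\subsection{The optimal path}

We reverse time and absorb $\beta$ into $\varphi$, so that $\int\varphi=\beta$ from now on. Consider
\begin{equation}\label{e.back}
-\partial_th=\frac12\Delta h+\frac12|\np h|^2+V\quad\text{for }t<T,\qquad h(T,\cdot)=\phi .
\end{equation}
The datum $\phi$ belongs to the class $\X$ of locally Lipschitz functions such that
\[
\|\phi\|_\kappa:=\operatorname*{ess\,sup}_x\la x\ra^{-\kappa}|\nabla\phi(x)|<\infty\qquad\text{for all }\kappa>0 .
\]
By Lemma~\ref{l.wp}, there is a unique solution that stays in $\X$. We write $h^H$ for the solution that vanishes at time $H$, and $h^H_c=h^H-\E h^H$. The solution of \eqref{e.main} has the law of $(t,x)\mapsto h^0(-t,x)$.

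For a fixed noise, let $P_{t,x}$ and $E_{t,x}$ be the law and the expectation of the diffusion
\[
dY_r=\np h(r,Y_r)dr+dB_r,\qquad Y_t=x,
\]
where $B$ is a standard Brownian motion. We add a superscript $H$ when $h=h^H$, and denote the filtration of the path by $(\G_r)$.

Let $h'$ solve \eqref{e.back} with datum $\phi'$ and forcing $V+U$, where $U$ is smooth in $x$ and $\int\|U(r)\|_\infty dr<\infty$. The difference $w=h'-h$ satisfies
\begin{equation}\label{e.diff}
-\partial_rw=\frac12\Delta w+\np h\cdot\nabla w+\frac12|\np w|^2+U .
\end{equation}
Put $\zeta=(\phi'-\phi)(Y_T)+\int_t^TU(r,Y_r)dr$, and drop the subscript $(t,x)$. By It\^o's formula and Girsanov's theorem,
\begin{equation}\label{e.ent}
w(t,x)=E\zeta+\Ent(P|P')=E'\zeta-\Ent(P'|P),\qquad\text{so}\qquad E\zeta\le w(t,x)\le\log Ee^\zeta .
\end{equation}
The last step is the Gibbs variational inequality.

Let $\phi$ be deterministic and $F=h(t,x)$. Shifting $\dot W$ by $\eta\in L^2$ adds $U=\varphi*\eta$ to $V$. By \eqref{e.ent}, this changes $F$ by $E\int U(r,Y_r)dr+O(\|\eta\|_2^2)$. Thus $F$ is Lipschitz and differentiable along $L^2$. It is therefore Malliavin differentiable \cite[Section 5.11]{Bog}, with
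\[
D_{r,y}F=E_{t,x}\varphi(Y_r-y),\qquad t<r<T .
\]
Set
\[
q_r(y)=P_{t,x}(|Y_r-y|\le1),\qquad\chi_r(y)=P_{t,x}(|Y_r^\perp-y^\perp|\le1).
\]
Whatever the noise is, $Y^\perp$ is a standard Brownian motion. Hence $\chi_r$ is deterministic, and
\begin{equation}\label{e.Dbound}
|D_{r,y}F|\les q_r(y)\le\chi_r(y)\les\frac1{1+r-t},\qquad\int q_r(y)dy=\mathsf v .
\end{equation}
This is where $d_\perp\ge2$ is used. Gaussian concentration now gives, for every interval $I\subset[t,T]$ and every $\theta\in\R$,
\begin{equation}\label{e.conc}
\log\E_Ie^{\theta(F-\E_IF)}\les\theta^2\int_I\frac{dr}{1+r-t}.
\end{equation}

\subsection{Shears}

The second basic tool describes the effect of moving the noise in the parallel directions. Let $\gamma$ be a deterministic, continuous, piecewise linear curve of parallel vectors on $[t,T]$, with $\gamma(T)=0$. Let $\tilde h$ and $\tilde P$ correspond to the datum $\phi$ and the noise $\dot W(r,y+\gamma(r))$, which is again a white noise. Let $P^\gamma_{t,x}$ be the law of $Y+\gamma$ under $\tilde P_{t,x-\gamma(t)}$.

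\begin{lemma}\label{l.shear}
Almost surely, for all $x$,
\[
\Ent(P_{t,x}|P^\gamma_{t,x})=\tilde h(t,x-\gamma(t))-h(t,x)+\frac12\int_t^T|\dot\gamma|^2dr-E_{t,x}\int_t^T\dot\gamma\cdot dY .
\]
Consequently, if $\gamma$ vanishes outside an interval $I\subset[t,T]$, then
\begin{equation}\label{e.shear}
\E_I\Ent(P_{t,x}|P^\gamma_{t,x})\le\E_I\big[h(t,x+\gamma(t))+h(t,x-\gamma(t))-2h(t,x)\big]+\int_I|\dot\gamma|^2dr .
\end{equation}
\end{lemma}

\begin{proof}
By the It\^o--Wentzell formula, $\hat h(r,x)=\tilde h(r,x-\gamma(r))$ solves \eqref{e.back} with the extra term $\dot\gamma\cdot\nabla\hat h$ on the right side. Under $P^\gamma_{t,x}$, the path has drift $\np\hat h+\dot\gamma$. The function $w=\hat h-h$ vanishes at time $T$, and
\[
-\partial_rw=\frac12\Delta w+\np h\cdot\nabla w+\frac12|\np w+\dot\gamma|^2-\frac12|\dot\gamma|^2+\dot\gamma\cdot\nabla h .
\]
Since $\np w+\dot\gamma$ is the difference of the two drifts, the identity follows from It\^o's formula under $P_{t,x}$. To get \eqref{e.shear}, add the identities for $\gamma$ and $-\gamma$, so that the last terms cancel. Then discard one entropy, and use that $\E_I\tilde h=\E_Ih$.
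\end{proof}

\subsection{The three main steps}

According to \eqref{e.conc}, each dyadic range of times contributes at most a constant to the variance of $h$. This constant is large when $\beta$ is large, so there is no small parameter at the outset. The first step produces one.

\begin{proposition}\label{p.infl}
Uniformly in $t<T$, $x$ and deterministic $\phi\in\X$, the variable $F=h(t,x)$ satisfies
\begin{equation}\label{e.expm}
\log\E e^{\theta(F-\E F)}\les\theta^2\log(2+|\theta|),\qquad\theta\in\R .
\end{equation}
If $1\le\ell\le T-t$ and $I=[t+\ell,T]$, then almost surely
\begin{equation}\label{e.infl}
\log\E_Ie^{\theta(F-\E_IF)}\les\theta^2e^{-(\log\ell)^{1/7}},\qquad|\theta|\le\ell^{1/4}.
\end{equation}
\end{proposition}

To prove this in Section~\ref{s.infl}, we use shears to show that the averaged law of the path is spread out in the parallel directions. Hypercontractivity turns this into a logarithmic gain over \eqref{e.conc}. That gain is just enough to compare the paths before and after a resampling of the noise, and the comparison gives \eqref{e.infl}.

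The second step, carried out in Section~\ref{s.hom}, is a homogenization estimate for the linearized equation.

\begin{proposition}\label{p.hom}
There is a positive definite matrix $a$ with the following property. Let $H\ge T$, let $f\in\X$ be $\F_{[T,\infty)}$-measurable with $|f|\le1$, and put $u(t,x)=E^H_{t,x}f(Y_T)$. Then, for each $S\in[T/2,7T/8]$, w.o.p.,
\[
\sup_{|x|\le T}|u(0,x)-(G_S*u(S,\cdot))(x)|\le\delta(T).
\]
The estimate is uniform in $H$, $f$ and $S$.
\end{proposition}

In Section~\ref{s.llt} we iterate this estimate to find the asymptotics of the Malliavin derivative
\[
f^H_s(x)=D_{0,0}h^H(-s,x)=E^H_{-s,x}\varphi(Y_0),\qquad s>0,\ H\ge0 .
\]

\begin{proposition}\label{p.llt}
For all $p\ge1$, we have $\E\|f_s^H\|_{L^1}^p+\E(s^{d/2}\|f_s^H\|_{L^\infty})^p\les_p1$. There is $\rho\in L^2(\Pb)$, with $\E\rho=\beta$, such that
\[
\E\|f^H_s-\rho\,G_s\|_{L^1}^2\to0\qquad\text{as }s,H\to\infty .
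\]
\end{proposition}

Both theorems then follow from the Clark--Ocone formula, with $\nu^2=\E\big[\E[\rho|\F_{[0,\infty)}]^2\big]$.

\section{The influence of the distant noise}\label{s.infl}

In this section $\phi$ is deterministic and $F=h(t,x)$. A \emph{window} is an interval $I=[s,s+\tau]\subset[t,T]$ with $1\le\tau\le s-t$. A bounded nonincreasing function $\omega$ on $(0,\infty)$ is \emph{admissible} if
\[
\Var_IF\le\omega(\tau)\frac\tau{s-t}\quad\text{almost surely},
\]
for all $t,x,T,\phi$ and all windows. When we estimate $\Var_IF$, we may condition on $h(s+\tau,\cdot)$ and so assume $T=s+\tau$. We call $r\in I$ \emph{interior} if its distance from both endpoints is at least $\sqrt\tau$. By \eqref{e.Dbound}, the other times contribute $O(\sqrt\tau/(s-t))$ to the variance formulas below.

\subsection{A logarithmic gain}

\begin{lemma}\label{l.spread}
If $r$ is interior and $\bar q=\E_Iq_r$, then $\int\bar q^2\chi_r^{-1}dy\les\tau^{-1/4}$.
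\end{lemma}

\begin{proof}
Let $\gamma$ be the tent function supported in $[r-\sqrt\tau,r+\sqrt\tau]$ with $\gamma(r)=be_1$, $b\in\R$. As $\gamma(t)=0$, the right side of \eqref{e.shear} equals $2b^2/\sqrt\tau$. The law of $Y_r$ under $\E_IP^\gamma_{t,x}$ is the translate by $be_1$ of its law under $\E_IP_{t,x}$. Pinsker's inequality gives
\[
\|\bar q(\cdot-be_1)-\bar q\|_{L^1}\les|b|\tau^{-1/4},
\]
so the measure $\partial_1\bar q$ has total variation $\les\tau^{-1/4}$. On almost every line in the direction $e_1$, the function $\chi_r$ is constant, $\int\bar q\,dy_1\le2\chi_r$, and $\bar q$ is at most its variation along the line. Hence $\int\bar q^2\chi_r^{-1}dy_1$ is at most twice this variation. It remains to integrate over the lines.
\end{proof}

\begin{lemma}\label{l.bks}
The function $\omega(\tau)=C/\log(2+\tau)$ is admissible for some $C$.
\end{lemma}

\begin{proof}
Let $\mathcal P_\lambda$ be the Ornstein--Uhlenbeck semigroup acting on the noise in $I$, and let $\|\cdot\|_p$ be the $L^p$ norm with respect to $\E_I$. The chaos expansion and Nelson's hypercontractivity theorem \cite{Nua} give
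\[
\Var_IF=\int_0^\infty\!e^{-\lambda}\int_I\int\|\mathcal P_{\lambda/2}D_{r,y}F\|_2^2\,dydrd\lambda\le\int_0^\infty\!e^{-\lambda}\int_I\int\|D_{r,y}F\|_{1+e^{-\lambda}}^2\,dydrd\lambda .
\]
Put $p=1+e^{-\lambda}$ and $\alpha=2/p-1=\tanh(\lambda/2)$. Since $q_r\le\chi_r$,
\[
\|q_r(y)\|_p^2\le(\chi_r^{p-1}\bar q)^{2/p}=\chi_r\,\bar q\,(\bar q/\chi_r)^\alpha .
\]
For interior $r$, we apply \eqref{e.Dbound}, Jensen's inequality for the probability measure $\bar q\,dy/\mathsf v$, and Lemma~\ref{l.spread}. This gives
\[
\int\|D_{r,y}F\|_p^2dy\les\frac{\tau^{-\alpha/4}}{s-t}.
\]
Finally, $\int_0^\infty e^{-\lambda}\tau^{-\tanh(\lambda/2)/4}d\lambda\les1/\log(2+\tau)$.
\end{proof}

Because the windows may be short, a variance bound yields exponential moments.

\begin{lemma}\label{l.bern}
Let $\omega$ be admissible, $1\le\ell\le T-t$ and $I=[t+\ell,T]$. Then, for $|\theta|\le\ell^{1/4}$,
\[
\log\E_Ie^{\theta(F-\E_IF)}\les\theta^2\Big(\ell^{-1/2}+\int_\ell^{T-t}\omega\big(\sqrt{r/2}\big)^{9/10}\frac{dr}r\Big).
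\]
\end{lemma}

\begin{proof}
Set $\ell_0=\ell$ and $\ell_{j+1}=\ell_j+\sqrt{\ell_j}$. Split $I$ into the windows $I_j=[t+\ell_j,t+\ell_{j+1}]$ and one last, shorter interval. By \eqref{e.conc}, the variable $\xi=\ell_j^{1/4}(F-\E_{I_j}F)$ is sub-Gaussian under $\E_{I_j}$, with a uniform constant. By admissibility, $\E_{I_j}\xi^2\le\omega(\sqrt{\ell_j})$. H\"older's inequality gives
\[
\E_{I_j}[\xi^2e^{|\xi|}]\le(\E_{I_j}\xi^2)^{9/10}\big(\E_{I_j}[\xi^2e^{10|\xi|}]\big)^{1/10}\les\omega(\sqrt{\ell_j})^{9/10}.
\]
Since $|\theta|\ell_j^{-1/4}\le1$, a second order Taylor expansion yields
\[
\log\E_{I_j}e^{\theta(F-\E_{I_j}F)}\les\theta^2\ell_j^{-1/2}\omega(\sqrt{\ell_j})^{9/10}.
\]
For the last interval, \eqref{e.conc} gives the bound $C\theta^2\ell^{-1/2}$. These estimates are uniform in the remaining noise. By Jensen's inequality, they also hold for the increments of the martingale obtained by revealing the intervals one at a time. Summing over the intervals gives the result.
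\end{proof}

Let $\tau$ be large and $T-t\le\tau$. We use \eqref{e.conc} for the times within $\ell=\log^4\tau$ of $t$, and Lemmas~\ref{l.bks} and \ref{l.bern} for the other times. This shows that
\begin{equation}\label{e.first}
\log\E e^{\theta(F-\E F)}\le v\theta^2\quad\text{for }|\theta|\le\log\tau,\qquad\text{where }v=C(\log\tau)^{1/10}.
\end{equation}

\subsection{Resampling the noise}

Let $t\le s\le r\le T$. Let $\dot W'$ agree with $\dot W$ before time $r$ and be an independent copy of it on $[r,T]$. Denote by $P$ and $P'$ the laws of the two corresponding paths started at $(t,x)$, restricted to $[t,r]$. Let $\hat\E$ be the average over both noises on $[s,T]$.

\begin{lemma}\label{l.resample}
Let $\tau$ be large and $T-r\le\tau$. Let $\Xi\in[0,1]$ be any function of the two noises and of the path on $[t,r]$. Then, almost surely,
\[
\hat\E E\,\Xi\le\tau^{-1/10}\quad\Longrightarrow\quad\hat\E E'\,\Xi\le e^{-(\log\tau)^{1/6}} .
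\]
The same holds with $E$ and $E'$ interchanged.
\end{lemma}

\begin{proof}
Let $\psi=h(r,\cdot)$ and $\bar\psi=\E\psi$. Let $h_0$ be the solution with the deterministic datum $\bar\psi$ at time $r$, and $P_0$ the law of its path. We also write $P_1=P$. With $v$ as in \eqref{e.first}, we claim that for $\{i,j\}=\{0,1\}$ and $4v\le L\le\log\tau$,
\begin{equation}\label{e.transfer}
\hat\E E_j\Xi\le e^{-L}\quad\Longrightarrow\quad\hat\E E_i\Xi\le9\exp\Big(-\frac1{64}\sqrt{L/v}\Big).
\end{equation}
By symmetry, the claim also holds with $P_1=P'$. Apply it first to pass from $P$ to $P_0$, and then to pass from $P_0$ to $P'$. Starting with $L=\frac1{10}\log\tau$, we obtain exponents of order $(\log\tau)^{9/20}$ and then $(\log\tau)^{7/40}$. As $7/40>1/6$, this proves the lemma.

To prove \eqref{e.transfer}, set $w=h-h_0$, $\zeta=(\psi-\bar\psi)(Y_r)$ and $M=\sqrt{Lv}$. Let $\mathcal B$ be the event that $|w(r',Y_{r'})|\ge M$ for some $r'\in[t,r]$. Let $\sigma$ be the first such time, or $r$ if there is none. By \eqref{e.ent} and the Markov property, for $\theta\ge1$,
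\[
e^{\theta|w(r',Y_{r'})|}\le E_0[e^{\theta|\zeta|}\,|\,\G_{r'}] .
\]
The law $P_0$ is independent of $\psi$. Thus Doob's inequality and \eqref{e.first}, with $\theta=M/(2v)$, give
\begin{equation}\label{e.Bsmall}
\hat\E P_0(\mathcal B)\le2e^{-\theta M+v\theta^2}=2e^{-L/4}.
\end{equation}

By \eqref{e.diff}, the process $w(r',Y_{r'})$ has drift $-\frac12|\np w|^2$ under $P_0$ and $\frac12|\np w|^2$ under $P_1$. It is bounded by $M$ until time $\sigma$. Hence, under either law and for every $r'$,
\[
E_i\Big[\int_{r'\wedge\sigma}^\sigma|\np w|^2\,\Big|\,\G_{r'}\Big]\le4M .
\]
Expanding the exponential, as in Khasminskii's lemma, we find that $A=\int_t^\sigma|\np w|^2$ satisfies $E_ie^{A/(8M)}\le2$. Under $P_i$, the logarithm of the density $dP_i/dP_j$ on $\G_\sigma$ is $N+A/2$, where $N$ is a continuous martingale with bracket $A$. Since $M\ge1$,
\[
P_i\Big(N+\frac A2>\frac L8\Big)\le P_i\Big(A>\frac L8\Big)+P_i\Big(N>\frac L{16},\ A\le\frac L8\Big)\le3e^{-L/(64M)} .
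\]
It follows that every $\G_\sigma$-measurable $\Xi'\in[0,1]$ satisfies
\[
E_i\Xi'\le e^{L/8}E_j\Xi'+3e^{-L/(64M)} .
\]
Taking $\Xi'=1_{\mathcal B}$ and using \eqref{e.Bsmall}, we get $\hat\E P_i(\mathcal B)\le5e^{-L/(64M)}$ for both values of $i$. Taking $\Xi'=\Xi1_{\mathcal B^c}$ then gives \eqref{e.transfer}.
\end{proof}

\subsection{Proof of Proposition~\ref{p.infl}}

Consider a window $I=[s,s+\tau]$ with $\tau$ large and $T=s+\tau$. For an interior $r$, let $k_r=\E_{[s,r]}q_r$. The Clark--Ocone formula \cite{Nua}, with the noise in $I$ revealed in decreasing time, and \eqref{e.Dbound} give
\begin{equation}\label{e.CO}
\Var_IF=\int_I\int\E_I\big(\E_{[s,r]}D_{r,y}F\big)^2dydr\les\frac1{s-t}\Big(\sqrt\tau+\int_{r\text{ interior}}\E_I\int\frac{k_r^2}{\chi_r}dydr\Big).
\end{equation}
In the setting of Lemma~\ref{l.resample}, take
\[
\Xi=\frac1{\mathsf v}\int_{|y-Y_r|\le1}\frac{k_r(y)}{\chi_r(y)}dy\in[0,1].
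\]
The function $k_r$ does not depend on the noise in $[s,r]$. Under $\hat\E$, its counterpart for $\dot W'$ is an independent copy with mean $\bar q$. Therefore
\[
\mathsf v\,\hat\E E\,\Xi=\E_I\int\frac{k_r^2}{\chi_r}dy,\qquad\mathsf v\,\hat\E E'\,\Xi=\int\frac{\bar q^2}{\chi_r}dy .
\]
The second quantity is $O(\tau^{-1/4})$ by Lemma~\ref{l.spread}. By Lemma~\ref{l.resample}, the first is $O(e^{-(\log\tau)^{1/6}})$. In view of \eqref{e.CO}, the function $\omega(\tau)=C\exp(-(\log(2+\tau))^{1/6})$ is admissible.

Lemma~\ref{l.bern} now gives \eqref{e.infl}. To obtain \eqref{e.expm}, combine \eqref{e.infl} for $\ell=1+\theta^4$ with \eqref{e.conc} for the times within $\ell$ of $t$. \qed

\section{Homogenization of the linearized equation}\label{s.hom}

\subsection{Preliminary bounds}

A random datum $\phi$ at time $T$ is \emph{regular} if it is $\F_{[T,\infty)}$-measurable and
\[
\sup_x\E e^{|\phi(x)|}\les1,\qquad\E\|\phi\|_\kappa^p\les_{p,\kappa}1\quad\text{for all }p\ge1,\ \kappa>0 .
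\]
By \eqref{e.expm} and Lemma~\ref{l.wp}, the datum $\lambda h_c^H(T,\cdot)$ is regular, uniformly in $H\ge T$ and $\lambda\in[0,1]$. In this section $\phi$ is regular and $T$ is large. We also fix an $\F_{[T,\infty)}$-measurable $f\in\X$ with $|f|\le1$, and set
\[
u(t,x)=E_{t,x}f(Y_T),\qquad\bar u(t,x)=\E_{[t,T]}u(t,x),\qquad\bar h(t,x)=\E_{[t,T]}h(t,x).
\]
The results of Section~\ref{s.infl} apply after conditioning on $\F_{[T,\infty)}$.

By Lemma~\ref{l.wp}, $K=1+\sup_{0\le t\le T}\|h(t)\|_{1/2}$ satisfies $(\E K^p)^{1/p}\les_pT^C$, with $C$ independent of $p$. The equation for $Y$ gives the crude bound
\begin{equation}\label{e.crude}
\sup_{t\le r\le T}|Y_r-x|\les K^2T^2+KT\la x\ra^{1/2}+\sup_{t\le r\le T}|B_r-B_t| .
\end{equation}
The function $u$ solves $-\partial_tu=\frac12\Delta u+\np h\cdot\nabla u$. By the interior gradient estimate and scaling, $|\nabla u(t,x)|\les K\la x\ra^{1/2}$ for $0\le t\le T-1$. The same argument with any exponent $\kappa$ shows that $u(t,\cdot)\in\X$.

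We use the following two observations without further comment. First, w.o.p., the functions $h,\bar h,u,\bar u$ are Lipschitz on any box with a constant that is a power of $T$. So a w.o.p.\ bound at each point extends to the whole box by a union bound over a net. We only ever need polynomially many values of the time variable. Second, suppose that a variable is bounded w.o.p.\ and has polynomially bounded second moment. By Markov's inequality, its conditional expectations obey the same bound w.o.p., up to an error $T^{-1}$. The same is true of averages of such variables over a parameter.

By \eqref{e.ent}, $|h-h^T|(t,x)\le\log E^T_{t,x}e^{|\phi(Y_T)|}$, and $P^T_{t,x}$ is independent of $\phi$. Together with \eqref{e.expm}, this shows that $\E\exp(\frac12|h(t,x)-\E h^T(t,0)|)\les1$. Hence, for each $t\in[0,T]$, w.o.p.,
\begin{equation}\label{e.flat}
|h(t,x)-\E h^T(t,0)|+|\bar h(t,x)-\E h^T(t,0)|\le\log^2(T+|x|)\qquad\text{for all }x\in\R^d .
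\end{equation}
Here we took a union bound over the balls of radius $2^jT$. For any $N\ge T$, the same bound holds with $N$ in place of $T$ in the logarithm, outside an event of probability $\les_AN^{-A}$.

\subsection{The displacement of the path}

\begin{lemma}\label{l.disp}
Let $0\le t<t'\le T$ with $t'-t\ge1$. Then, w.o.p., for all $x\in\R^d$,
\[
P_{t,x}\Big(|Y_{t'}-x|>\sqrt{t'-t}\,\log^7(T+|x|)\Big)\le e^{-\log^2(T+|x|)} .
\]
\end{lemma}

\begin{proof}
Fix $N\ge T$ and $p=\log^3N$. We show that, outside an event of probability $\les_AN^{-A}$,
\begin{equation}\label{e.pmom}
(E_{t,x}|Y_{t'}-x|^p)^{1/p}\les\sqrt{t'-t}\,\log^6N\qquad\text{for all }|x|\le N .
\end{equation}
The lemma follows by Markov's inequality and a union bound over $N=2^jT$. We may assume that $K\le N^C$.

Consider the dyadic subintervals $J$ of $[t,t']$ of generation at most $n=\lceil C'\log N\rceil$, where $C'$ is a large constant. Let $t_J$ be the left endpoint of $J$, and put
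\[
m_J(z)=E_{t_J,z}\int_J\np h(r,Y_r)dr .
\]
Apply Lemma~\ref{l.shear} on $[t_J,T]$ with $\dot\gamma=|J|^{-1/2}e1_J$, where $\pm e$ is a parallel coordinate vector. As entropy is nonnegative,
\[
|J|^{-1/2}e\cdot m_J(z)\le\tilde h(t_J,z+|J|^{1/2}e)-h(t_J,z)+\frac12 .
\]
The fields $\tilde h$ and $h$ have the same law, and there are polynomially many intervals. So, by \eqref{e.flat}, we may assume that
\[
|m_J(z)|\les|J|^{1/2}\log^2(N+|z|)\qquad\text{for all }J\text{ and }z .
\]

If $J$ has generation less than $n$ and halves $J_1,J_2$, define
\[
\xi_J=m_{J_1}(Y_{t_{J_1}})+m_{J_2}(Y_{t_{J_2}})-m_J(Y_{t_J}).
\]
If $J$ has generation $n$, define $\xi_J=\int_J\np h(r,Y_r)dr-m_J(Y_{t_J})$. Then
\[
Y_{t'}-x=B_{t'}-B_t+m_{[t,t']}(x)+\sum_J\xi_J .
\]
Within each generation, the $\xi_J$ are martingale differences under $P_{t,x}$. By \eqref{e.crude}, their $L^p$ norms are $\les|J|^{1/2}\log^2N$. For generation $n$ we use here that the integral has norm at most $|J|N^C\le|J|^{1/2}$, by the choice of $C'$. Burkholder's inequality bounds the $L^p$ norm of the sum over one generation by $Cp\sqrt{t'-t}\log^2N$. Adding up the generations proves \eqref{e.pmom}.
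\end{proof}

\subsection{Regularity and loss of memory}

The next lemma says that $u$ is close to its average, and that it varies slowly below the diffusive scale.

\begin{lemma}\label{l.reg}
For each $t\in[0,7T/8]$, w.o.p., for all $x,x'$ in a box,
\[
|u(t,x)-\bar u(t,x')|\le\delta+\Big(\frac{|x-x'|}{\sqrt T}\Big)^{1/4}\log^CT .
\]
\end{lemma}

\begin{proof}
By shifting time, we may take $t=0$. It suffices to treat fixed $x,x'$ with $|x-x'|\le\sqrt T/8$. Set
\[
S=\sqrt T\max(1,|x-x'|),\qquad n=\lfloor\sqrt S\rfloor,\qquad r_j=S+jn\quad(0\le j\le n),
\]
so that $S\le r_j\le2S\le T/4$. Let $\hat\E$ denote the average over the noise in $[S,T]$ and over any resampled copy of it. The proof has four steps.

(i) \emph{Averaging over the distant noise.} Let $F_\eta$ be the value of the solution at $(0,x)$ for the datum $\phi+\eta f$. By \eqref{e.ent} and Hoeffding's lemma,
\[
0\le\eta^{-1}(F_\eta-F_0)-u(0,x)\le\eta .
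\]
Apply \eqref{e.infl} with $\ell=S$ and $|\theta|=\exp(\frac12(\log S)^{1/7})$. It shows that w.o.p.\ $|F_\eta-\hat\E F_\eta|\le|\theta|^{-1/2}$, and likewise for $F_0$. Choosing $\eta=|\theta|^{-1/4}$, we obtain
\begin{equation}\label{e.s1}
u(0,x)=\hat\E u(0,x)+O(\delta)\qquad\text{w.o.p.}
\end{equation}

(ii) \emph{Resampling at a typical time.} Under $P=P_{0,x}$, the process $u(r,Y_r)$ is a martingale bounded by one. Hence the variables
\[
\Xi_j=\frac14|u(r_j,Y_{r_j})-u(r_{j-1},Y_{r_{j-1}})|^2
\]
satisfy $\sum_j\hat\E E\,\Xi_j\le1$. For all but $\sqrt n$ indices $j$, we therefore have $\hat\E E\,\Xi_j\le n^{-1/2}\le T^{-1/10}$. Fix such a $j$, and let $P'$ be the law of the path when the noise in $[r_j,T]$ is resampled. Lemma~\ref{l.resample} gives $\hat\E E'\,\Xi_j\le\delta$.

Next, we compare $P$ and $P'$ on $[0,r_{j-1}]$. Put $\psi=h(r_{j-1},\cdot)$ and $\bar\psi=\E_{[r_j,T]}\psi$. Let $P_0$ be the law of the path for the datum $\bar\psi$ at time $r_{j-1}$. It does not depend on the noise in $[r_j,T]$. With $\zeta=(\psi-\bar\psi)(Y_{r_{j-1}})$, we get from \eqref{e.ent}, Jensen's inequality and \eqref{e.infl} that
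\[
\E_{[r_j,T]}\Ent(P_0|P)\le\E_{[r_j,T]}\big[\log E_0e^\zeta-E_0\zeta\big]\le\sup_z\log\E_{[r_j,T]}e^{\psi(z)-\bar\psi(z)}\le\delta .
\]
The same holds for $P'$, so $\hat\E\,d_{\rm TV}(P,P')\le\delta$ on $[0,r_{j-1}]$. Combining the two comparisons,
\[
\hat\E u(0,x)=\hat\E E\,u(r_{j-1},Y_{r_{j-1}})=\hat\E E'u(r_j,Y_{r_j})+O(\delta).
\]
The law $P'$ is independent of the original noise in $[r_j,T]$, so we may replace $u$ by $\bar u$ on the right side. After that we may replace $E'$ by $E$, as they have the same distribution under $\hat\E$. Averaging over $j$ and including the few exceptional indices, we arrive at
\begin{equation}\label{e.s2}
\hat\E u(0,x)=\frac1n\sum_{j=1}^n\hat\E E_{0,x}\bar u(r_j,Y_{r_j})+O(\delta).
\end{equation}

(iii) \emph{Regularity of $\bar u$ in the parallel directions.} Let $r=r_j$, and let $b$ be a parallel vector. Use \eqref{e.shear} on $[r,T]$ with $\gamma(s)=-b(T-s)/(T-r)$. Since $\gamma(T)=0$, the mean of $f(Y_T)$ under $\E_{[r,T]}P^\gamma_{r,z}$ is $\bar u(r,z+b)$. Pinsker's inequality gives
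\[
|\bar u(r,z+b)-\bar u(r,z)|^2\les\Theta(z,b):=\bar h(r,z+b)+\bar h(r,z-b)-2\bar h(r,z)+\frac{|b|^2}{T-r}.
\]
In particular, $\Theta\ge0$ for all $z$ and $b$. This means that $\bar h(r,z)+|z^\parallel|^2/(2(T-r))$ is convex in $z^\parallel$. Thus $\Theta(z,\cdot)$ is convex and vanishes at the origin. For $|b|\le\sqrt T$, it follows that
\[
\Theta(z,b)\le\frac{|b|}{\sqrt T}\,\Theta\Big(z,\sqrt T\frac b{|b|}\Big).
\]
By \eqref{e.flat}, w.o.p., for all $z$ in a box and all parallel $b$,
\begin{equation}\label{e.s3}
|\bar u(r,z+b)-\bar u(r,z)|\les\Big(\frac{|b|}{\sqrt T}\Big)^{1/2}\log T .
\end{equation}

(iv) \emph{The transverse directions.} By Lemma~\ref{l.disp} and \eqref{e.s3}, we may replace $Y_{r_j}^\parallel$ by $x^\parallel$ in \eqref{e.s2}, with an error $(S/T)^{1/4}\log^CT$. The law of $Y^\perp_{r_j}$ is Gaussian and does not depend on the noise. Together with \eqref{e.s1}, this shows that w.o.p.
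\[
u(0,x)=\Gamma(x)+O\big(\delta+(S/T)^{1/4}\log^CT\big),\qquad\Gamma(x)=\frac1n\sum_{j=1}^n\int\bar u(r_j,x^\parallel,z)G^\perp_{r_j}(z-x^\perp)dz .
\]
The same holds at $x'$. Since $\Gamma$ is $\F_{[T,\infty)}$-measurable, it also holds for $\bar u(0,x')$. Finally, \eqref{e.s3} and the smoothness of $G^\perp_{r_j}$ give
\[
|\Gamma(x)-\Gamma(x')|\les\Big(\frac{|x-x'|}{\sqrt T}\Big)^{1/2}\log T+\frac{|x-x'|}{\sqrt S}+\frac1T .
\]
The lemma follows from the choice of $S$.
\end{proof}

As a consequence, the solution forgets where it was started.

\begin{lemma}\label{l.forget}
Let $H\ge T$ and $0\le t\le T-\sqrt T$. Then, w.o.p., for all $x$ in a box,
\[
|h^H_c(t,x)-h_c^T(t,x)|\le\delta .
\]
Moreover, w.o.p., for all $x$ in a box, the restrictions of $P^H_{0,x}$ and $P^T_{0,x}$ to $[0,T-\sqrt T]$ are within $\delta$ in total variation.
\end{lemma}

\begin{proof}
For the first claim we may take $t=0$, after replacing $T$ by $T-t\ge\sqrt T$. Let $\phi=h_c^H(T,\cdot)$, and let $E^{(\lambda)}$ correspond to the regular datum $\lambda\phi$. By \eqref{e.ent}, the solution at $(0,x)$ is convex in $\lambda$, with subgradient $E^{(\lambda)}_{0,x}\phi(Y_T)$. Hence
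\[
F:=h^H(0,x)-\E h^H(T,0)-h^T(0,x)=\int_0^1E^{(\lambda)}_{0,x}\phi(Y_T)d\lambda .
\]
By \eqref{e.crude} and \eqref{e.flat}, truncating $\phi$ at $\pm\log^3T$ changes the integrand by at most $T^{-1}$, w.o.p. We apply Lemma~\ref{l.reg} with $x=x'$ to the truncated function divided by $\log^3T$. This gives $F=\E_{[0,T]}F+O(\delta)$ w.o.p. In addition,
\[
\E_{[0,T]}F-\E F=\E_{[0,T]}\big[h^H(0,x)-\E_{[T,H]}h^H(0,x)\big],
\]
which is $O(\delta)$ w.o.p.\ by \eqref{e.infl}. Since $F-\E F=h^H_c(0,x)-h^T_c(0,x)$, the first claim follows.

For the second claim, use \eqref{e.ent} with terminal time $T'=T-\sqrt T$. The sum of the two relative entropies equals $E^H_{0,x}\zeta-E^T_{0,x}\zeta$, where $\zeta=(h^H_c-h^T_c)(T',Y_{T'})$. This is at most $\delta$ by the first claim, \eqref{e.crude} and \eqref{e.flat}. We conclude by Pinsker's inequality.
\end{proof}

\subsection{The effective diffusivity}

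For the rest of the section we take $\phi=h_c^H(T,\cdot)$, with $H\ge T$. Let $\mu_S$ be the law of $Y_S$ under $\E P^S_{0,0}$, and let $\Sigma(S)$ be its covariance matrix. The law of $V$ is invariant under $x\mapsto-x$, so $\mu_S$ is symmetric. By Lemma~\ref{l.disp}, and by \eqref{e.crude} on the exceptional events,
\begin{equation}\label{e.third}
\int|z|^3\mu_S(dz)\les S^{3/2}\log^CS,\qquad S\ge2 .
\end{equation}

\begin{lemma}\label{l.step}
Let $t\ge0$, $S\ge\sqrt T$ and $t+S\le7T/8$. Then, w.o.p., for all $x$ in a box,
\[
\bar u(t,x)=\big(\mu_S*\bar u(t+S,\cdot)\big)(x)+O(\delta).
\]
\end{lemma}

\begin{proof}
Put $t'=t+S$ and $t''=t'-\sqrt S$. By Lemma~\ref{l.disp} and the Markov property, $|Y_{t'}-Y_{t''}|\le T^{1/4}\log^CT$ with probability at least $1-T^{-1}$, under both $P^H_{t,x}$ and $P^{t'}_{t,x}$. We use Lemma~\ref{l.reg}, then Lemma~\ref{l.forget}, and then Lemma~\ref{l.reg} again:
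\begin{align*}
u(t,x)=E^H_{t,x}u(t',Y_{t'})&=E^H_{t,x}\bar u(t',Y_{t''})+O(\delta)\\
&=E^{t'}_{t,x}\bar u(t',Y_{t''})+O(\delta)=E^{t'}_{t,x}\bar u(t',Y_{t'})+O(\delta).
\end{align*}
The law $P^{t'}_{t,x}$ depends only on the noise in $[t,t']$, while $\bar u(t',\cdot)$ is $\F_{[T,\infty)}$-measurable. Applying $\E_{[t,T]}$ gives the result.
\end{proof}

\begin{lemma}\label{l.a}
There is a positive definite matrix $a$ such that $|\Sigma(S)-Sa|\le S\delta(S)$ for large $S$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l.step} with $H=T$ and $f(x)=\cos(\xi\cdot x)$. By stationarity and symmetry, $\bar u(t,x)=\hat\mu_{T-t}(\xi)\cos(\xi\cdot x)$, where $\hat\mu$ is the characteristic function. Thus, for $\sqrt T\le S\le T/2$ and all $\xi$,
\[
\hat\mu_T(\xi)=\hat\mu_S(\xi)\hat\mu_{T-S}(\xi)+O(\delta).
\]
Expanding at $|\xi|=\delta^{1/3}/\sqrt T$ and using \eqref{e.third}, we find
\[
|\Sigma(T)-\Sigma(S)-\Sigma(T-S)|\le T\delta(T).
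\]
The case $S=T/2$ shows that $\Sigma_\infty(S)=\lim_j2^{-j}\Sigma(2^jS)$ exists, and that $|\Sigma_\infty(S)-\Sigma(S)|\le S\delta(S)$ for large $S$. The general case shows that $\Sigma_\infty$ is additive. It is also bounded on some interval, so $\Sigma_\infty(S)=Sa$ for a matrix $a$.

It remains to show that $a$ is nondegenerate. If $\xi^\parallel=0$, then $\xi\cdot a\xi=|\xi|^2$, because $Y^\perp$ is a Brownian motion. Otherwise, use the shear from step (iii) of Lemma~\ref{l.reg} with the zero datum. Now $\bar h$ is constant in space, so $d_{\rm TV}(\mu_S,\mu_S(\cdot-b))\le|b|/\sqrt{2S}$ for parallel $b$. Take $b$ of length $\sqrt S$ in the direction of $\xi^\parallel$. Then $\mu_S$ gives mass at most $0.9$ to $\{|\xi\cdot z|<\xi\cdot b/2\}$. Hence $\xi\cdot\Sigma(S)\xi\ge S|\xi^\parallel|^2/40$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.hom}}

Fix $\delta_0=\exp(-(\log T)^{c})$, with $c\in(0,1)$ so small that $\delta_0$ bounds the errors $\delta$ in Lemmas~\ref{l.reg}, \ref{l.step} and \ref{l.a} at all scales above $\sqrt T$. Let $n=\lceil\delta_0^{-1/2}\rceil$ and $\eta=\delta_0^{1/20}$. We apply Lemma~\ref{l.step} $n$ times, with time step $S/n$. By \eqref{e.third}, the probability that one of $n$ independent steps with law $\mu_{S/n}$ exceeds $T$ is at most $T^{-1}$. Therefore, w.o.p., on $\{|x|\le T\}$,
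\[
\bar u(0,\cdot)=\mu_{S/n}^{*n}*\bar u(S,\cdot)+O(\delta_0^{1/2}).
\]
Let $\bar u_\eta$ be a mollification of $\bar u(S,\cdot)$ at scale $\eta\sqrt T$. By Lemma~\ref{l.reg}, it is within $O(\delta_0+\eta^{1/4}\log^CT)$ of both $\bar u(S,\cdot)$ and $u(S,\cdot)$ on any box. Lindeberg's replacement argument, with \eqref{e.third} and Lemma~\ref{l.a}, gives
\begin{align*}
\|\mu_{S/n}^{*n}*\bar u_\eta-G_S*\bar u_\eta\|_\infty&\les S\delta_0\|\nabla^2\bar u_\eta\|_\infty+n(S/n)^{3/2}\|\nabla^3\bar u_\eta\|_\infty\log^CT\\
&\les\delta_0\eta^{-2}+n^{-1/2}\eta^{-3}\log^CT .
\end{align*}
All these errors are of the form $\delta$. Since $|u(0,\cdot)-\bar u(0,\cdot)|\le\delta_0$ by Lemma~\ref{l.reg}, the proof is complete. \qed

\section{Proof of Proposition~\ref{p.llt}}\label{s.llt}

All estimates here are uniform in $H\ge0$, which we omit from the notation. The bound \eqref{e.crude}, applied on $[-s,0]$, shows that a path from $(-s,x)$ can end in the unit ball only if $|x|\les1+K^2s^2+\sup|B|$. Consequently,
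\begin{equation}\label{e.tail}
(\E|f_s(x)|^p)^{1/p}\les_p(1+s)^C\la x\ra^{-d-2}.
\end{equation}
Here $C$ depends only on $d$. By Lemma~\ref{l.disp}, we also have, w.o.p.\ in the parameter $s$,
\begin{equation}\label{e.tail2}
|f_s(x)|\les e^{-\log^2(s+|x|)}\qquad\text{for all }|x|\ge\sqrt s\log^8s .
\end{equation}

Take any sequence with $s_0\in[1,2]$ and $s_{j+1}/s_j\in[2,4]$. Define
\[
e_j=f_{s_{j+1}}-G_{s_{j+1}-s_j}*f_{s_j},\qquad M_j=s_j^{d/2}\|f_{s_j}\|_{L^\infty}.
\]
We apply Proposition~\ref{p.hom} on the time interval $[-s_{j+1},-s_j/2]$, to the function $f_{s_j/2}/\|f_{s_{j-1}}\|_{L^\infty}$. This function is bounded by one, by the maximum principle. We get $|e_j|\le\delta(s_j)\|f_{s_{j-1}}\|_{L^\infty}$ on the ball of radius $\sqrt{s_j}\log^9s_j$. Outside this ball we use \eqref{e.tail2}. Thus, w.o.p.\ in the parameter $s_j$,
\begin{equation}\label{e.ej}
\|e_j\|_{L^1}+s_j^{d/2}\|e_j\|_{L^\infty}\le\delta(s_j)(1+M_{j-1}),\qquad\|f_{s_j}\|_{L^1}\le s_j^d .
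\end{equation}
Let $j_*\ge1$ be the first index from which \eqref{e.ej} always holds. Then $s_*=s_{j_*}$ has bounded moments of all orders.

For $n>i$, we have the identity
\begin{equation}\label{e.duh}
f_{s_n}=G_{s_n-s_i}*f_{s_i}+\sum_{j=i}^{n-1}G_{s_n-s_{j+1}}*e_j .
\end{equation}
Take $i=j_*$. For $j<n-1$, we have $s_n-s_{j+1}\ge s_n/2$, and we use the $L^1$ bound in \eqref{e.ej}. For $j=n-1$, we use the $L^\infty$ bound. This gives
\[
M_n\les s_*^d+\sum_{j=j_*}^{n-1}\delta(s_j)(1+M_{j-1}).
\]
For $j\le j_*$, the trivial bound $M_j\les s_*^{d}$ holds. Since $\sum_j\delta(s_j)\les1$, the discrete Gr\"onwall inequality yields $\sup_nM_n\les s_*^d$. Inserting this into \eqref{e.ej} and \eqref{e.duh}, we get, for $n>i\ge j_*$,
\[
\|f_{s_n}\|_{L^1}\les s_*^d,\qquad\|f_{s_n}-G_{s_n-s_i}*f_{s_i}\|_{L^1}\les s_*^d\,\delta(s_i).
\]
On the events $\{j_*>n\}$ and $\{j_*>i\}$, which have superpolynomially small probability, we use \eqref{e.tail} and the Cauchy--Schwarz inequality instead. Any $s\ge1$ belongs to a sequence of the above form, and \eqref{e.tail} covers $s\le1$. This proves the moment bounds in the proposition. Any pair $S\ge1$, $s\ge2S$ also belongs to such a sequence, so
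\begin{equation}\label{e.cauchy}
\sup_{H\ge0}\ \sup_{s\ge2S}\E\|f^H_s-G_{s-S}*f^H_S\|_{L^1}^2\to0\qquad\text{as }S\to\infty .
\end{equation}

Set $\rho_S^H=\int f_S^Hdx$. By spatial stationarity, $\E\rho_S^H=\int\varphi=\beta$. For fixed $S$, the second part of Lemma~\ref{l.forget}, together with \eqref{e.tail} and dominated convergence, shows that $\rho_S^H$ has a limit $\rho_S$ in $L^2(\Pb)$ as $H\to\infty$. By \eqref{e.cauchy}, $\rho_S$ converges in $L^2(\Pb)$ to some $\rho$ as $S\to\infty$. Finally, for fixed $S$, \eqref{e.tail} implies that
\[
\sup_H\E\|G_{s-S}*f_S^H-\rho_S^HG_s\|_{L^1}^2\to0\qquad\text{as }s\to\infty .
\]
Combining these three limits with \eqref{e.cauchy} completes the proof. \qed

\section{Proof of Theorems~\ref{t.main} and \ref{t.stat}}

The exponential moment bound in Theorem~\ref{t.main} is \eqref{e.expm}.

By Lemma~\ref{l.forget} and \eqref{e.expm}, $h_c^H(t,x)$ converges in every $L^p(\Pb)$ as $H\to\infty$. The convergence also holds locally uniformly in $x$, in probability. The limit $\Psi$ is space-time stationary, and $\Psi(t,\cdot)$ is a regular datum by Fatou's lemma.

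For $r>0$, the function $h^H-\E h^H(t+r,0)$ is the solution with datum $h_c^H(t+r,\cdot)$. By \eqref{e.ent} and \eqref{e.crude}, it converges to the solution with datum $\Psi(t+r,\cdot)$. Hence $\E h^H(t,0)-\E h^H(t+r,0)$ converges as well. Its limit is independent of $t$, additive in $r$ and nonnegative, so it equals $vr$ for some $v$. Thus $\Psi-vt$ solves \eqref{e.back}. Reversing time gives the first two claims of Theorem~\ref{t.stat}.

We prove the two scaling limits together. Let
\[
X_\eps=\eps^{1+d/2}\int h_c^H(-t/\eps^2,x)g(\eps x)dx .
\]
For Theorem~\ref{t.main}, we take $H=0$. For Theorem~\ref{t.stat}, we take $H=H_\eps$ so large that $\eps^2H_\eps\to\infty$, and that replacing $h_c^H$ by $\Psi$ changes $X_\eps$ by $o(1)$ in $L^2(\Pb)$. The Clark--Ocone formula, with time running downward, reads
\[
X_\eps=\int_{-t/\eps^2}^H\int\E[D_{r,y}X_\eps|\F_{[r,\infty)}]\,dW(r,y).
\]
Let $\vartheta_{r,y}$ be the shift of the noise that moves $(r,y)$ to the origin. With $s=r+t/\eps^2$, we have
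\[
D_{r,y}X_\eps=\eps^{1+d/2}\int g(\eps y+\eps z)\,f_s^{H-r}(z)\circ\vartheta_{r,y}\,dz .
\]
We now replace $f_s^{H-r}$ by $\rho G_s$. By It\^o's isometry, stationarity and Young's convolution inequality, the mean square error is at most
\[
\int_{-t/\eps^2}^H\min\Big(\|g\|_{L^2}^2\,\E\|f_s^{H-r}-\rho G_s\|_{L^1}^2,\ \eps^{-d}\|g\|_{L^1}^2\,\E\|f_s^{H-r}-\rho G_s\|_{L^2}^2\Big)\eps^2dr .
\]
By Proposition~\ref{p.llt}, the minimum is $\les\min(1,(\eps^2s)^{-d/2})$, and it tends to zero for almost every fixed value of $\eps^2s$. As $d\ge3$, the integral tends to zero by dominated convergence. Setting $\bar\rho=\E[\rho|\F_{[0,\infty)}]$, we conclude that
\[
X_\eps=\eps^{1+d/2}\int_{-t/\eps^2}^H\int\bar\rho\circ\vartheta_{r,y}\;(G_{t+\eps^2r}*g)(\eps y)\,dW(r,y)+o_{L^2}(1).
\]

The integral on the right is the terminal value of a continuous martingale. The field $\bar\rho^2\circ\vartheta_{r,y}$ is integrable, stationary and ergodic. By the mean ergodic theorem, the bracket of the martingale converges in $L^1(\Pb)$ to
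\[
\nu^2\int_0^{t_*}\|G_s*g\|_{L^2}^2ds,\qquad\nu^2=\E\bar\rho^2\ge(\E\rho)^2=\beta^2 .
\]
Here $t_*=t$ for Theorem~\ref{t.main}, and $t_*=\infty$ for Theorem~\ref{t.stat}. This is the variance of $\int\U(t,x)g(x)dx$. The martingale central limit theorem gives \eqref{e.limit}. The same argument applies to linear combinations of finitely many such variables, which gives the joint convergence. \qed

\appendix

\section{Well-posedness and gradient bounds}

Let $Z(t,x)=\int_t^TV(r,x)dr$, a field that is smooth in $x$ and H\"older continuous in $t$. We say that $h$ solves \eqref{e.back} if $\tilde v=h-Z$ is continuous up to time $T$, equals $\phi$ there, and is a classical solution of
\begin{equation}\label{e.v}
-\partial_t\tilde v=\frac12\Delta(\tilde v+Z)+\frac12|\np(\tilde v+Z)|^2,\qquad t<T .
\end{equation}
For $L\ge1$, define
\[
Z_{\kappa,L}=\sup_{T-L\le t\le T}\ \sup_x\ \la x\ra^{-\kappa}\sum_{j\le3}|\nabla^jZ(t,x)| .
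\]
By stationarity, Sobolev embedding and Doob's inequality, $\E Z_{\kappa,L}^p\les_{p,\kappa}L^{p/2}$.

\begin{lemma}\label{l.wp}
Almost surely, for every $\phi\in\X$, equation \eqref{e.back} has a unique solution such that $\|h(t)\|_\kappa$ is locally bounded in $t\le T$ for each $\kappa>0$. For $\kappa\in(0,1/4]$, there is $C=C(\kappa)$ such that
\begin{align}
\sup_{T-L\le t\le T}\|h(t)\|_{2\kappa}&\le\big(1+L+Z_{\kappa,L}+\|\phi\|_\kappa\big)^C,\label{e.ga}\\
\|h(T-2)\|_{2\kappa}&\le\Big(2+Z_{\kappa,2}+\log\Big(1+\int e^{2|\phi(x)|}\la x\ra^{-d-1}dx\Big)\Big)^C.\label{e.gb}
\end{align}
\end{lemma}

\begin{proof}
Suppose first that $\phi$ and $Z$ are smooth and compactly supported in $x$. Then \eqref{e.v} has a classical solution with bounded derivatives \cite[Chapter V]{LSU}. By It\^o's formula,
\[
\tilde v(t,x)=\sup_\alpha E\Big[\phi(Y_T)+\int_t^T\Big(\frac12\Delta Z+\alpha\cdot\nabla Z-\frac12|\alpha|^2\Big)(r,Y_r)dr\Big].
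\]
The supremum is over adapted parallel controls, with $dY=\alpha\,dr+dB$ and $Y_t=x$, and it is attained at $\alpha=\np h$.

Put $A=\int_t^T|\alpha|^2dr$ and $B^*=\sup_r|B_r-B_t|$, so that
\[
N:=\sup_r\la Y_r\ra\le\la x\ra+\sqrt{LA}+B^* .
\]
We write $\Lambda$ for a power of the bracket on the right side of the estimate being proved. The exponent may change from line to line. For any $\eta\in(0,1)$, Young's inequality gives
\begin{equation}\label{e.young}
E\big[N^\kappa(L+\sqrt{LA}+B^*)\big]\le\eta EA+(2L/\eta)^C\la x\ra^{2\kappa}.
\end{equation}
Up to the factors $Z_{\kappa,L}$ and $\|\phi\|_\kappa$, the left side bounds the $Z$ terms in the control formula and $E|\phi(Y_T)-\phi(x)|$. Comparing the optimal control with $\alpha=0$, we get $EA\le\Lambda\la x\ra^{2\kappa}$. Next, differentiate \eqref{e.v} and apply It\^o's formula along the optimal path. For $t\le r\le T$, this gives
\begin{equation}\label{e.grad}
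|\nabla\tilde v(t,x)|\le E|\nabla\tilde v(r,Y_r)|+CZ_{\kappa,L}E\big[N^\kappa(L+\sqrt{LA})\big].
\end{equation}
Taking $r=T$ proves \eqref{e.ga}.

For general data, cut off $Z$, and cut off and mollify $\phi-\phi(0)$. This increases the norms in \eqref{e.ga} by at most a constant factor. Interior parabolic estimates then give a subsequence that converges to a solution satisfying \eqref{e.ga}. Uniqueness follows from \eqref{e.ent}, whose derivation needs only the sublinear growth of the gradients. The control formula and \eqref{e.grad} remain valid for the same reason.

To prove \eqref{e.gb}, take $L=2$ and $t\in[T-2,T-1]$. The law of $Y$ has entropy at most $\frac12EA$ with respect to Wiener measure. Hence
\[
E|\phi(Y_T)|\le\frac14EA+\frac12\log Ee^{2|\phi(x+B_T-B_t)|}.
\]
The density of $x+B_T-B_t$ at $z$ is $\les\la x\ra^{d+1}\la z\ra^{-d-1}$. The control formula and \eqref{e.young} now give
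\[
|\tilde v(t,x)|+EA\le\Lambda\la x\ra^{2\kappa}.
\]
Along the optimal path from $(T-2,x)$, we have
\[
\int_{T-2}^r\nabla\tilde v\cdot dB=\tilde v(r,Y_r)-\tilde v(T-2,x)+\int_{T-2}^r\Big(\frac12\Delta Z+\alpha\cdot\nabla Z-\frac12|\alpha|^2\Big)dr' .
\]
The supremum of the absolute value of the right side over $r\le T-1$ has mean at most $\Lambda\la x\ra^{2\kappa}$. By Davis' inequality,
\[
E\int_{T-2}^{T-1}|\nabla\tilde v(r,Y_r)|dr\le E\Big(\int_{T-2}^{T-1}|\nabla\tilde v(r,Y_r)|^2dr\Big)^{1/2}\le\Lambda\la x\ra^{2\kappa}.
\]
Averaging \eqref{e.grad} over $r\in[T-2,T-1]$ proves \eqref{e.gb}.
\end{proof}

\end{document}
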